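\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\ba}{\mathbf a}
\newcommand{\sm}{\setminus}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}

\title[Mapping class groups of $S^1\times D^3$ and the $4$-torus]{On the topological mapping class groups of $S^1\times D^3$ and the $4$-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

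\begin{abstract}
We compute $\pi_0\Homeo(S^1\times D^3)$ up to bounded torsion. It is the product of a free abelian group, with an explicit basis of barbell diffeomorphisms, and a group of exponent dividing $16$. The homotopically trivial mapping classes of $S^1\times S^3$ and of the $4$-torus have the same structure. These computations rest on a general upper bound. On a compact oriented $4$-manifold with good fundamental group, if a homeomorphism is stably isotopic to the identity then its eighth power is isotopic to a product of arc-pushing maps along unknotted spheres. When $\pi_2$ vanishes these can be taken to be barbells with unlinked cuffs.
\end{abstract}

\subjclass[2020]{Primary 57K40; Secondary 57N37, 57S05}
\keywords{4-manifolds, isotopy, pseudo-isotopy, barbells}
\maketitle

\section{Introduction}

This paper determines the topological mapping class group of $S^1\times D^3$ up to bounded torsion.

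\begin{thm}\label{main}
The group $\pi_0\Homeo(S^1\times D^3)$ is the direct product of a free abelian group, with basis the barbell diffeomorphisms $\theta(g,h)$ for integers $0<2g<h$, and a group in which the order of every element divides $16$.
\end{thm}

Homeomorphisms fix the boundary pointwise. The cuffs of the barbell $\theta(g,h)$ are two unlinked, unknotted $2$-spheres, with meridians $x$ and $y$. Its bar spells the commutator $[t^gxt^{-g},t^hyt^{-h}]$, where $t$ generates $\pi_1(S^1\times D^3)$.

Budney and Gabai \cite{BG1} and Watanabe \cite{W} proved that the smooth mapping class group of $S^1\times D^3$ has infinite rank, and Budney and Gabai \cite{BG2} then proved this for homeomorphisms. Many more topological mapping classes have since been detected \cite{LXZ1,LXZ2,Niu2,GN,Cha}. All of these results are lower bounds. For simply connected $4$-manifolds the upper bound is the theorem of Perron and Quinn that pseudo-isotopy implies isotopy \cite{Per,Q3,GGHKP}. For closed manifolds with fundamental group $\Z$ there is a classification up to pseudo-isotopy \cite{SW}, but a method for passing from pseudo-isotopy to isotopy has been lacking, as is pointed out in \cite{OPRW}. As far as we know, the next theorem is the first upper bound of this kind in the presence of a fundamental group.

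Call a homeomorphism \emph{stably trivial} if it becomes isotopic to the identity after connected sum with copies of $S^2\times S^2$. Let $\cB(X)\subset\pi_0\Homeo(X)$ be the subgroup generated by arc-pushing maps with unknotted cuffs (Definition \ref{push}). \emph{Good} groups are those for which Freedman's disc embedding theorem holds. They include all virtually solvable groups.

\begin{thm}\label{general}
Let $X$ be a compact connected oriented topological $4$-manifold with good fundamental group, and let $f$ be a stably trivial homeomorphism of $X$. Then $f^8\in\cB(X)$. If $\pi_2X=0$, then $f^8$ is isotopic to a product of barbell maps whose cuffs are unlinks.
\end{thm}

Every homeomorphism pseudo-isotopic to the identity is stably trivial, provided $X$ is smooth, $\pi_1X$ has no $2$-torsion and $\Wh_2(\pi_1X)=0$ (Proposition \ref{stable}). We give two further applications. Let $\Homeo_0$ denote the homeomorphisms homotopic to the identity. A \emph{triangle} in a free abelian group is a three-element subset that is not an arithmetic progression, taken up to translation and negation.

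\begin{thm}\label{closed}
Let $X$ be $T^4$ or $S^1\times S^3$. Then $\pi_0\Homeo_0(X)$ is the direct product of a free abelian group, with a basis consisting of one barbell diffeomorphism for each triangle in $\pi_1X$, and a group in which the order of every element divides $16$.
\end{thm}

For comparison, Hatcher \cite{Hat} and Hsiang and Sharpe \cite{HS} showed that $\pi_0\Homeo_0(T^n)$ is an infinite sum of copies of $\Z/2$ when $n\ge 6$.

\begin{thm}\label{balls}
Every locally flat, properly embedded $3$-ball in $S^1\times D^3$ with boundary $\{1\}\times S^2$ is ambient isotopic, rel boundary, to $b\,e(\{1\}\times D^3)$ for a unique integral combination $b$ of the barbells in Theorem \ref{main} and a unique mapping class $e$ with $e^{16}=1$.
\end{thm}

We do not determine the torsion factors, and the results say nothing about smooth isotopy. Nor do they apply to hyperbolic manifolds, whose fundamental groups are not good according to \cite{OA}.

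Here is the idea behind Theorem \ref{general}. As in Quinn's work \cite{Q3}, a stably trivial homeomorphism is encoded by a configuration of spheres with two systems of Whitney discs, and it is trivial if the two systems are isotopic. After taking a power and composing with barbells, the two systems are compressions of one surface along dual sets of curves. Such compressions are isotopic as soon as the compressing discs are disjoint. Making them disjoint is a problem without parameters, and the disc embedding theorem solves it once further barbells have removed the intersection numbers. The plan of isotoping Whitney discs by means of Freedman's theorem goes back to Perron's treatment of the simply connected case \cite{Per}, and common stabilizations of surfaces were studied by Baykur and Sunukjian \cite{BS}.

Section \ref{barbells} reduces $\cB(X)$ to the $\theta$ barbells. Its point of view, through loops of arcs and circles, is that of \cite{BG1,GH,Ko}. Section \ref{theta} proves that the $\theta$ barbells are independent, using a cohomological form of the triple intersection invariants of Kuperberg and Thurston \cite{KT}, Lescop \cite{Les} and Watanabe \cite{W}. Related computations of the Budney--Gabai invariant are in \cite{Niu1}. The upper bound occupies Sections \ref{discs} and \ref{stabsec}, and Section \ref{apps} proves the remaining theorems.

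\section{Barbell homeomorphisms}\label{barbells}

Unless we say otherwise, a $4$-manifold is compact, connected, oriented and topological. Submanifolds are locally flat. Homeomorphisms preserve the orientation, and homeomorphisms and isotopies fix the boundary. We write $\pi$ for the fundamental group and $\lambda$ for the intersection number in $\Z[\pi]$. We freely use isotopy extension \cite{EK} and the following tools from \cite[Chapters 8 and 9]{FQ}: transversality, existence and uniqueness of normal bundles, the fact that homotopic arcs or circles are isotopic, and the extension of a smoothing of a compact codimension zero submanifold to the complement of finitely many points. The Alexander trick gives the following.
\begin{equation}\label{alex}
\parbox{0.85\textwidth}{A homeomorphism supported in disjoint balls, or in a tubular neighbourhood of null-homotopic circles, is isotopic to the identity.}
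\end{equation}

A \emph{barbell} in a $4$-manifold consists of two disjoint oriented $2$-spheres $S_1,S_2$ with trivial normal bundles, the \emph{cuffs}, joined by an arc, the \emph{bar}. Its neighbourhood $S^2\times D^2\,\natural\, S^2\times D^2$ is the exterior of two arcs in $D^4$. The \emph{barbell map} $\beta$ is obtained by swinging one arc around the other \cite{BG1}, \cite[\S2]{BG2}. If the cuffs are based compatibly along the bar, its effect on the homotopy class of a disc or sphere $A$ is
\begin{equation}\label{variation}
\beta(A)=A+\lambda(A,S_1)S_2-\lambda(A,S_2)S_1 .
\end{equation}
By Orson and Powell \cite{OP}, a homeomorphism $h$ of $N=\natural^n S^2\times D^2$ is determined up to isotopy by its variation $h_*-1\colon H_2(N,\partial N)\to H_2(N)$. So the class of $\beta$ does not depend on framings, and exchanging the cuffs inverts it. Also, if one cuff is the tube sum of two core spheres of $\natural^3S^2\times D^2$ and the other cuff is the third, then $\beta$ is the product of the two corresponding barbell maps.

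\begin{defn}\label{push}
Let $Y$ be a smooth $4$-manifold with boundary, and regard $V=Y\natural(\natural^nS^2\times D^2)$ as the exterior of $n$ boundary-parallel arcs in $Y$. The meridian spheres of the arcs are the \emph{cuffs} of $V$. A \emph{push} is a diffeomorphism of $V$ whose extension to $Y$ is smoothly isotopic to the identity. Equivalently, it comes by isotopy extension from a loop of framed arcs. We let $\cB(X)\subset\pi_0\Homeo(X)$ be the subgroup generated by pushes, implanted along topological embeddings $V\to X$ for which each cuff on its own is unknotted, that is, bounds a $3$-ball in $X$.
\end{defn}

This subgroup is normal. Taking $Y=S^2\times D^2$ shows that it contains every barbell map with an unknotted cuff.

\begin{lem}\label{erase}
Let $V\subset X$ have unknotted cuffs, and suppose that $Y=S^1\times D^3$ with core null-homotopic in $X$. Then every diffeomorphism $h$ of $V$ represents an element of $\cB(X)$.
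\end{lem}

\begin{proof}
The extension of $h$ to $Y$ is isotopic to a diffeomorphism $h'$ supported in a smaller copy of $Y$ that misses the arcs. Then $hh'^{-1}$ is a push, and $h'$ is trivial in $X$ by \eqref{alex}.
\end{proof}

Fix an unlink $U_1\cup U_2$ in a ball of $X$, with meridians $x,y$. A word $w\in\pi*\langle x,y\rangle$ determines a bar from $U_1$ to $U_2$, and hence a class $\beta(w)\in\cB(X)$. Each $\beta(w)$ is supported near a circle. So these classes commute with each other, and we write them additively. They are central in $\pi_0\Homeo_0(X)$, because an element of that group can be isotoped to fix the ball and the bar.

\begin{prop}\label{unlinked}
If $\pi_2X=0$, then the classes $\beta(w)$ generate $\cB(X)$.
\end{prop}

\begin{proof}
Fill in only the last arc and argue as in Lemma \ref{erase}. This writes a push of $n$ arcs as a product of a push of one arc and a push of $n-1$ arcs, with the same cuffs. So we may assume that there is one arc, with unknotted cuff $U\subset\partial V$.

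Surger $X$ along $U$, just outside $V$. The result $X'\cong X\#S^1\times S^3$ contains $Y$, and the dual circle $c$ meets $Y$ in the arc. Extend the smoothing of $Y$ and of a neighbourhood of $c$ to the complement of finitely many points, and remove a small ball about a point of $c\sm Y$. The push now comes from a loop of framed arcs in a smooth $4$-manifold with $\pi_2=0$. By Dax's theorem (see \cite{Ga2}), such a loop is homotopic to a product of loops that swing a piece of the arc around a meridian sphere of another piece. The framings add nothing, as $\pi_2SO(3)=0$. Each of these loops gives a barbell map whose cuffs are two meridian spheres of $c$. In $X$ they are parallel copies of $U$, so they form an unlink.
\end{proof}

Now let $\pi$ be free abelian, written additively in subscripts and arguments. For $g\in\pi$ let $x_g$ and $y_g$ be the conjugates of $x$ and $y$ by $g$, and put
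$$\theta(g,h)=\beta(x_g\,y_h\,x_g^{-1}y_h^{-1}).$$
For each triangle $\tau$ choose a representative $\{0,g,h\}$ and set $\theta_\tau=\theta(g,h)$. Let $\Theta(X)$ be the subgroup generated by the $\theta_\tau$.

\begin{prop}\label{relations}
If $\pi$ is free abelian and $\pi_2X=0$, then $2\cB(X)\subset\Theta(X)$.
\end{prop}

\begin{proof}
We use three moves.

(i) The occurrences of $y^{\pm1}$ in $w$ are the points where the bar crosses a $3$-ball bounded by $U_2$. Divide them into two sets, and cut the ball along a disc that separates the sets. This presents $U_2$ as a tube sum, so $\beta(w)=\beta(w')+\beta(w'')$, where each of $w',w''$ retains one set of occurrences. In particular $\beta(w)=0$ if $y$ does not occur, and then the word $uyy^{-1}v$ shows that inverting a lone occurrence changes the sign. The same holds for $x$.

(ii) Shrink $U_2$ and carry it around a loop $z\in\pi*\langle x\rangle$. This gives $\beta(w)=\beta(w'z)$, where $w'$ is obtained by substituting $zyz^{-1}$ for $y$.

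(iii) Exchanging the cuffs gives $\beta(w)=-\beta(\bar w^{-1})$, where $\bar w$ is obtained by exchanging $x$ and $y$.

By (i), and (ii) with $z\in\pi$, the group $\cB(X)$ is generated by $P(g,h)=\beta(y_hx_g)$ and $Q(g,h)=\beta(x_gy_h)$. Also $\theta=Q-P$ by (i). Apply (ii) to $w=y_h$ and $z=x_g$ to get
$$0=\beta(x_{g+h}\,y_h\,x_{g+h}^{-1}\,x_g)=\theta(g+h,h)+P(g,h).$$
Hence the $\theta(g,h)$ generate. By (iii), $P$ and $Q$ are antisymmetric, so
$$\theta(g,h)=-\theta(h,g),\qquad \theta(g,h)=-\theta(g,g-h).$$
Regard $\theta(g,h)$ as a function of the triple $(0,g,h)$ modulo translation. The first relation exchanges the last two entries. The second exchanges the first two and negates all three. These involutions generate the product of the symmetric group with $\{\pm1\}$, so $\theta$ is alternating and invariant under negation. A triple with a repeated entry, or one in arithmetic progression, is fixed by a symmetry that changes the sign, and then $2\theta=0$. Every other triple gives $\pm\theta_\tau$ for some $\tau$.
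\end{proof}

\section{$\pi_0\Homeo_0(X)$ and the $\theta$ barbells}\label{theta}

In this section $X$ is $S^1\times S^3$ or $T^4$. The universal cover $\tilde X$ is a Lie group with $\pi$ as a central subgroup, and $(p,q)\mapsto(p,p^{-1}q)$ identifies
$$Z=(\tilde X\times\tilde X)/\pi$$
with $X\times\tilde X$. Every $f\in\Homeo_0(X)$ induces a homeomorphism $\hat f=\tilde f\times\tilde f$ of $Z$, independent of the lift $\tilde f$. It preserves $X\times\{a\}$ for each $a\in\pi$.

Let $\ba=(a_1,a_1',a_2,a_2',a_3,a_3')$ be six distinct elements of $\pi$, and put $K_i=X\times\{a_i,a_i'\}$. Write $H_i^*$ for \v Cech cohomology with supports in the closed subsets that are relatively compact in $Z$ and miss $K_j$ for $j\ne i$. Choose disjoint arcs $\gamma_i\subset\tilde X$ from $a_i$ to $a_i'$, and let $\omega_i\in H^3_i(Z\sm K_i;\Z)$ be dual to $X\times\gamma_i$. Since the arcs are disjoint, $\omega_i\omega_j=0$ for $i\neq j$.

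Call $f$ \emph{admissible} if $\hat f^*\omega_i=\omega_i$ for all $i$. By the Wang sequence, $\omega_i$ then extends to a class $u_i$ on the mapping torus of $\hat f|Z\sm K_i$, with the corresponding supports. The product $u_1u_2u_3$ is a compactly supported class of degree $9$ on an oriented $9$-manifold. We define $\Phi_\ba(f)\in\Z$ to be its value on the fundamental class.

\begin{lem}\label{hom}
$\Phi_\ba$ is a well-defined homomorphism on the admissible subgroup of $\pi_0\Homeo_0(X)$. If a positive power of $f\in\Homeo_0(X)$ is admissible, so is $f$.
\end{lem}

\begin{proof}
Two choices of $u_1$ differ by the image of some $v\in H^2_1(Z\sm K_1)$ in the Wang sequence. This changes $\Phi_\ba$ by the value of $v\,\omega_2\omega_3=0$. The same applies to $u_2$ and $u_3$. Isotopic maps have isomorphic mapping tori. For additivity, extend the $\omega_i$ over the bundle on a pair of pants with the two given monodromies, and use this bundle as a bordism.

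The map $\hat f$ preserves the fibres of $Z\to X$ and covers a map homotopic to the identity. The cohomology of a fibre, with our supports, is dual to the homology of $\tilde X$ minus four points relative to $\{a_i,a_i'\}$. This is free abelian, and $\hat f$ acts trivially on it. So $\hat f^*$ is a unipotent automorphism of the free abelian group $H^3_i(Z\sm K_i)$, and it has the same fixed vectors as its powers.
\end{proof}

\begin{prop}\label{value}
Let $0,g,h\in\pi$ be distinct. Then $\theta(g,h)$ is admissible, and $\Phi_\ba(\theta(g,h))$ is a sum of terms $\pm1$. There is one term for each choice of elements $m_i\in\{a_i,a_i'\}$ and a sign $\epsilon$ such that $\{\epsilon m_1,\epsilon m_2,\epsilon m_3\}$ is a translate of $\{0,g,h\}$.
\end{prop}

\begin{proof}
Let $V$ be a smooth neighbourhood of $U_1\cup U_2$ together with two bars, spelling $w=[x_g,y_h]$ and $1$. Let $\ell$ be the circle formed by the bars, so that $V\simeq U_1\vee U_2\vee\ell$. Since $\beta(1)=0$, we can represent $\theta(g,h)$ by $f=\beta_w\beta_1^{-1}$, the quotient of the two barbell diffeomorphisms. The variations of the two factors cancel in $V$.

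\step{The mapping torus of $f|V$.} Let $\alpha_0=1$. Let $\alpha_1,\alpha_2,\alpha_3$ be closed forms on $V$ with disjoint supports, dual to the cocore discs of $U_1$ and $U_2$ and to the mid-ball $H$ of the first bar. Then $f^*\alpha_r-\alpha_r=d\nu_r$ with $\nu_r$ supported in the interior of $V$. Extend $\alpha_r$ over the mapping torus as $\tilde\alpha_r=\alpha_r+d(\chi_r(s)\nu_r)$, where $s\in[0,3]$ and $\chi_r$ rises from $0$ to $1$ on $[r-1,r]$. Because the supports are disjoint, only the middle interval contributes to the triple product:
\begin{equation}\label{one}
\int\tilde\alpha_1\tilde\alpha_2\tilde\alpha_3=\pm\int_Hf^*\alpha_1\wedge\nu_2=\pm1 .
\end{equation}
Indeed, the integral over $H$ is the linking number of the curves in which the preimages of the two cocores under $\beta_w$ meet the mid-ball, and these form a Hopf link \cite[\S2]{BG2}.

\step{A normal form for $\omega_i$.} The manifold $V$ lifts to $V_0\subset\tilde X$. Let $V_n$ be its translate by $n\in\pi$, and let $O=\tilde X\sm\bigcup V_n$. In the complement of the lifted cuffs, the lift of $\ell$ in $V_n$ is a commutator of a meridian of $U_1$ in $V_{n+g}$ and a meridian of $U_2$ in $V_{n+h}$. In particular all linking numbers between different $V_n$ vanish. So $\omega_i$ restricts to zero on $V_0\times V_n\subset Z$ for $n\ne a_i,a_i'$. Such a set meets $K_j$ in its diagonal or not at all, and $H^3(V\times V,\text{diagonal})$ injects into $H^3(V\times V)$. We can therefore represent $\omega_i$ by a form that vanishes near all these sets.

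Put $\hat K_i=K_i\cup(V_0\times V_{a_i})\cup(V_0\times V_{a_i'})$, and let $V'\subset\operatorname{int}V_0$ be a smaller copy containing the support of $f$. The sets $V_0\times O$ and $O\times V_0$ are disjoint in $Z$. By the K\"unneth formula we can change our form on $Z\sm\hat K_i$ by an exact one so that
$$\omega_i=\textstyle\sum_r\alpha_r\times\eta^i_r\quad\text{on }V'\times O,$$
and similarly on $O\times V'$. Here $\eta^i_r$ is a closed form on $\tilde X\sm(V_{a_i}\cup V_{a_i'})$ that vanishes near infinity and near the other $V_n$. For $r=1,2,3$ it is dual to a chain bounded by the difference of the copies of $U_1$, $U_2$, $\ell$ respectively in $V_{a_i}$ and $V_{a_i'}$. Replacing $\alpha_r$ by $\tilde\alpha_r$ extends $\omega_i$ to a closed form $\hat u_i$ on the mapping torus of $\hat f|Z\sm\hat K_i$.

By duality, the cohomology of the pair $(Z\sm K_i,Z\sm\hat K_i)$ in degree $d$ is two copies of $H_{8-d}(V\times V,\text{diagonal})$. This vanishes for $d\le3$. So restriction from $Z\sm K_i$ to $Z\sm\hat K_i$ is injective on $H_i^3$ and bijective on $H^2_i$. It follows that $f$ is admissible and that, over $\R$, we can take $u_i=\hat u_i$ outside a small neighbourhood of $\hat K_i$. The other two forms vanish on that neighbourhood, so $\Phi_\ba(f)=\int\hat u_1\hat u_2\hat u_3$.

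\step{The integral.} Away from $V'\times O$ and $O\times V'$ the forms are pulled back from the $8$-manifold $Z$, so their product vanishes. The contribution of $V'\times O$ is a sum of terms
$$\pm\int\tilde\alpha_r\tilde\alpha_{r'}\tilde\alpha_3\cdot\int_O\eta^i_r\,\eta^j_{r'}\,\eta^k_3,\qquad r,r'\in\{1,2\},\quad\{i,j,k\}=\{1,2,3\}.$$
Let $C\subset\tilde X$ be the complement of the four unlinked spheres associated with $\eta^i_r$ and $\eta^j_{r'}$. The second factor evaluates the product of these two classes in $H^1(C)$ on a surface bounded by two lifts of $\ell$. Since $H_2(C)=0$, we may use the punctured tori that exhibit these lifts as commutators. The lift in $V_{m_k}$ then contributes only if the two meridians in its commutator are detected, one each, by $\eta^i_r$ and $\eta^j_{r'}$, and in that case it contributes $\pm1$. This requires $r\ne r'$, say $(r,r')=(1,2)$, together with $m_k+g\in\{a_i,a_i'\}$ and $m_k+h\in\{a_j,a_j'\}$. With \eqref{one} this gives the terms with $\epsilon=1$. Since $V_n\times V_0=V_0\times V_{-n}$ in $Z$, the set $O\times V'$ gives those with $\epsilon=-1$.
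\end{proof}

\begin{cor}\label{dual}
Given a finite set of triangles and a member $\tau$, there is an $\ba$ such that $\Phi_\ba(\theta_\tau)=\pm1$ and $\Phi_\ba(\theta_{\tau'})=0$ for the other members $\tau'$. In particular the $\theta_\tau$ are a basis of $\Theta(X)$.
\end{cor}

\begin{proof}
Let $\{a_1,a_2,a_3\}$ represent $\tau$, and take the $a_i'$ far from this set and from each other. Then only $m_i=a_i$ can contribute. Only one sign $\epsilon$ contributes, since a three-element set that is a translate of its negative is an arithmetic progression.
\end{proof}

\section{Isotopies of discs with dual spheres}\label{discs}

A subset of a $4$-manifold is \emph{negligible} if removing it does not change the fundamental group. We use the disc embedding theorem in the following form \cite[Theorem 5.1A]{FQ}, \cite{PRT}.

\begin{quote}
In a $4$-manifold with good fundamental group, let $W_i$ be properly immersed discs with disjoint embedded boundaries. Suppose that there are classes $T_i\in\pi_2$ with $\lambda(W_i,T_j)=\delta_{ij}$ and $\lambda(T_i,T_j)=0$ for all $i,j$. Then there are disjoint embedded discs with the same framed boundaries as the $W_i$.
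\end{quote}

In an oriented manifold, $\lambda(T_i,T_i)=0$ implies that $T_i$ has a framed representative with zero self-intersection number, as the usual statement requires. Our $T_i$ will come from tori in the boundary that lift to the universal cover. Such tori define classes in $\pi_2$, and all intersection numbers between them vanish. The \emph{rim torus} over a curve in a surface is the restriction of the normal circle bundle to the curve.

The first lemma is the Whitney trick as it is used in the $s$-cobordism theorem \cite[Chapter 7]{FQ}.

\begin{lem}\label{separate}
Let $Y$ have good fundamental group. Let $A$ and $B$ each be a negligible union of disjoint properly embedded discs, with $\partial A\cap\partial B=\emptyset$ and $\lambda(A_i,B_j)=0$ for all $i,j$. Suppose that the whole collection $\{A_i,B_j\}$ has algebraically dual spheres with even Euler numbers. Then $A$ can be isotoped off $B$, rel boundary.
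\end{lem}

\begin{proof}
The kernel $P$ of $\pi_1(Y\sm(A\cup B))\to\pi_1Y$ is normally generated by the meridians of $A$, because $B$ is negligible. It is likewise normally generated by those of $B$. The algebraic duals show that the preimage of $Y\sm(A\cup B)$ in the universal cover has $H_1=0$, so $P$ is perfect. Hence $P$ is normally generated by finitely many commutators of a meridian of $A$ with a meridian of $B$. Each is killed by a finger move of $A$ through $B$. After this isotopy $A\cup B$ is negligible, and the algebraic duals can be made geometric.

Pair the points of $A\cap B$ by immersed Whitney discs in the exterior of $A\cup B$. Correct the framings by interior twists, and by boundary twists followed by tubing into the even duals. The Clifford torus at one corner of each Whitney disc is dual to it. The disc embedding theorem gives disjoint embedded framed Whitney discs, and the Whitney moves separate $A$ from $B$.
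\end{proof}

The next lemma will be used twice. A \emph{dual pair} in a $4$-manifold $M$ consists of two unions $R=\bigsqcup R_i$ and $G=\bigsqcup G_i$ of embedded spheres with trivial normal bundles, such that $R_i$ meets $G_j$ transversely in $\delta_{ij}$ points. Let $P\subset M$ be either a dual pair or a negligible union of disjoint properly embedded discs. A dual pair is also negligible, as the boundary of its neighbourhood consists of $3$-spheres. Let $D$ be obtained from $P$ by finger moves, all running between $R$ and $G$ in the first case. Then $D$ is negligible.

A finger, or a double point, joins two lifted components in the universal cover. Its \emph{label} is the $\pi$-orbit of this unordered pair. Since $P$ is negligible, the labels of the fingers determine the finger arcs up to isotopy, and hence determine $D$. Fix a smoothing near $D$. Let $\cG(D)$ be the group of homeomorphisms of $M$ that preserve $D$, are smooth near $D$, and have a $\pi$-equivariant lift preserving each lifted component and its orientation.

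We single out two kinds of element. One is \emph{local} if it is supported in a ball that meets $D$ in two discs, each unknotted on its own. For the second kind, let $e$ be a simple closed curve in $D$ missing the double points. It bounds a disc in the domain of $D$, and pushing the interior of that disc off $D$ along a normal field gives an immersed disc. A \emph{cap} for $e$ is an embedded disc with the same framed boundary and with interior disjoint from $D$. A neighbourhood of a cap is a ball $D^3\times I$ meeting $D$ in $S^1\times I$. Rotate $D^3\times\{s\}$ through the angle $4\pi s$ about the axis of $S^1$, and taper off to the identity using a null-homotopy of this loop in $SO(3)$. The resulting \emph{double twist} $t_e\in\cG(D)$ is supported in the ball (compare \cite{Hir}). Near $D$ it is the square of the Dehn twist about $e$ times the identity of the normal disc.

\begin{lem}\label{braids}
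Suppose that a cap has been chosen for every $e$. Let $\cN\subset\cG(D)$ be the normal subgroup generated by the local elements, the $t_e$, and the elements isotopic to the identity in $\cG(D)$. For every $k\in\cG(D)$, the power $k^4$ is congruent modulo $\cN$ to an element that is the identity near $D$. If $P$ is a dual pair, this holds for $k^2$.
\end{lem}

\begin{proof}
The map $k$ permutes the double points, preserving labels and signs. We may assume that all double points with a given label lie in one chart $D^2\times\C$, in which $D$ is the union of $D^2\times0$ and the graph of a function $u$. Any permutation of the zeros of $u$ that preserves signs is induced by a diffeomorphism $b$ of $D^2$, fixed near the boundary, with $u\circ b=u$ near the zeros. Then $(u\circ b)/u=\exp\psi$ with $\psi$ compactly supported. The map $(z,v)\mapsto(b(z),v\exp\psi(z))$ preserves both sheets, and it can be cut off for large $|v|$ to give a local element. So we may assume that $k$ fixes every double point. If $P$ is a dual pair, $k$ preserves the two sheets at each of them. Otherwise we replace $k$ by $k^2$ to arrange this.

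Isotope $k$ to be the identity near the double points and a bundle map near the rest of $D$. Let $D^\circ$ be the union of planar surfaces obtained by deleting neighbourhoods of the double points. In a framing of the normal bundle of $D$, the germ of $k$ is given by a mapping class $b$ of $D^\circ$ rel boundary and a class $\xi\in H^1(D^\circ,\partial D^\circ)$ that records the rotation of the normal discs. A full rotation of one sheet about a double point, tapered off in a small ball, is an isotopy in $\cG(D)$. It changes $\xi$ by the class dual to the boundary curve on the other sheet. These classes generate, so we may assume $\xi=0$.

It remains to see that $b^2$ is a product of squares of Dehn twists and their inverses (compare \cite{BM}). The mapping class group of a disc with holes in a row is generated by twists about round curves enclosing consecutive holes. Two such curves are disjoint or meet twice. In the second case the lantern relation says that the product of the two twists is, modulo squares of twists, a product of commuting involutions. So the two twists commute modulo squares, and the quotient by squares of twists is abelian of exponent $2$.
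\end{proof}

We can now isotope discs. Unlike the light bulb theorem \cite{Ga1}, the next statement does not ask for a common dual.

\begin{prop}\label{isotopy}
Let $E$ have good fundamental group. Let $F=\bigsqcup F_i$ be properly embedded discs, and let $S=\bigsqcup S_i$ be embedded spheres with trivial normal bundles such that $F_i$ meets $S_j$ transversely in $\delta_{ij}$ points. Let $k$ be a homeomorphism of $E$ with an equivariant lift fixing the preimage of $\partial F$, and suppose that each $kF_i$ is homotopic to $F_i$ rel boundary. Then $k^4F$ is isotopic to $\beta F$, where $\beta$ is a product of barbell maps each having a cuff that is unknotted in $E$.
\end{prop}

\begin{proof}
The duals make $F$, and hence $kF$, negligible. After a small isotopy there is a smoothing of $E$ minus finitely many points in which $F$ and $kF$ are smooth. They are homotopic and have the same framed boundary, so they are regularly homotopic. Thus a surface $D$ obtained from $F$ by finger moves is smoothly ambient isotopic to a surface $D'$ obtained from $kF$ by finger moves. The labels of the fingers are those of the negative double points, so $kD$ and $D'$ are obtained from $kF$ by fingers with the same labels. By uniqueness of arcs and of normal bundles, we may isotope $k$ into $\cG(D)$.

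Every curve $e\subset D$ has a cap. To see this, tube the pushed-off disc into copies of the $S_i$ to get an immersed disc in the exterior of $D$. The rim torus over $e$ is dual to it, so the disc embedding theorem applies. All elements of $\cN$ are isotopic to the identity of $E$, by \eqref{alex}. So by Lemma \ref{braids}, $k^4$ is isotopic to a homeomorphism $l$ that is the identity near $D$.

At the tip of each finger, remove the two double points by tubing one sheet along the Whitney arc in the other. Thin tubes give an embedded surface $\Sigma$ near which $l$ is the identity. This surface is obtained from $F$ by attaching one $1$-handle for each finger. The core of the handle runs out along the finger arc, around a meridian of $F$, and back. Since $F$ is negligible, the cores are isotopic to short trivial arcs. So we may regard $\Sigma$ as the connected sum of $F$ with unknotted tori in small balls that miss $S$.

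The $i$th torus carries standard compressing discs $A_i$ and $B_i$, on opposite sides, whose boundaries $a_i$ and $b_i$ meet once. In the exterior $Y$ of $\Sigma$, the unions $A$ and $B$ are disjoint. The exterior of $\Sigma\cup A\cup B$ is that of $F$, so $\pi_1Y=\pi_1E$ and both $A$ and $B$ are negligible in $Y$. Write $\Sigma/A$ for the result of compressing $\Sigma$ along $A$. Both $\Sigma/A$ and $\Sigma/B$ are isotopic to $F$, and they are isotopic to each other within a regular neighbourhood of $\Sigma\cup A\cup B$. The last statement depends only on that neighbourhood. So it also holds for any two \emph{disjoint} systems of discs in $Y$ with the framed boundaries of $A$ and $B$.

We next remove the intersection numbers of $A$ with $lB$. View the $i$th handle as a thin tube about an arc, with cocore $B_i$, and let $L_i$ be a linking sphere of that arc. It is unknotted in $E$, it misses $\Sigma\cup S$, and it meets $A$ in one point of $A_i$. Take the rim torus over a parallel copy of $a_j$, and compress it along a meridian of $\Sigma$, using a tube along $\Sigma$ and a parallel copy of a component of $S$. This gives an embedded sphere $T_j\subset Y$ close to $\Sigma\cup S$, and hence disjoint from all $L_i$. It is homologous to the rim torus in the universal cover. So it has trivial normal bundle, and with suitable basings
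$$\lambda(T_j,A_i)=\lambda(T_j,T_i)=0,\qquad\lambda(T_j,lB_i)=\delta_{ij}.$$
By \eqref{variation}, a barbell map in $Y$ with cuffs $L_i$ and $T_j$ adds $\pm gT_j$ to the class of $A_i$, where the sign and $g\in\pi$ are at our disposal. It fixes the classes of the other discs of $A$ and of all the $T$'s. Hence a product $\beta$ of such maps satisfies $\lambda(\beta A_i,lB_j)=0$ for all $i,j$.

The systems $\beta A$ and $lB$ are negligible. Rim tori over parallels of the $b_i$ and $a_j$ give algebraic duals to the whole collection, with zero self-intersection. By Lemma \ref{separate}, $\beta A$ can be isotoped off $lB$. Therefore $\Sigma/\beta A=\beta(\Sigma/A)$ is isotopic to $\Sigma/lB=l(\Sigma/B)$. That is, $\beta F$ is isotopic to $k^4F$.
\end{proof}

\section{Stably trivial homeomorphisms}\label{stabsec}

A \emph{stabilization} of $f\in\pi_0\Homeo(X)$ is obtained by choosing a representative that is the identity on finitely many disjoint balls, summing a copy of $S^2\times S^2$ into each ball, and extending by the identity. We call $f$ \emph{stably trivial} if some stabilization is isotopic to the identity. Such an isotopy can be made stationary on further balls, at the cost of pushing those balls along loops that miss the summands. This changes only the representative of $f$. It follows that the stably trivial classes form a subgroup, and that $f$ is stably trivial if one of its stabilizations is.

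If $R\subset M$ is a union of disjoint spheres with trivial normal bundles, let $M_R$ be the result of surgery on $R$. In our cases the dual circles in $M_R$ are null-homotopic. A homeomorphism $k\colon(M,R)\to(M,R')$ can be isotoped to respect tubular neighbourhoods, and then it induces $k_R\colon M_R\to M_{R'}$. By isotopy extension, two choices differ up to isotopy by a homeomorphism supported near the dual circles. So by \eqref{alex} the isotopy class of $k_R$ depends only on that of $k$ as a map of pairs. For the same reason:
\begin{equation}\label{local}
\parbox{0.85\textwidth}{If $k$ preserves $R$ and is supported in a ball that meets $R$ in one unknotted disc, or not at all, then $k_R=1$.}
\end{equation}
For a dual pair $(R,G)$, both $M_R$ and $M_G$ are obtained from the exterior of $R\cup G$ by filling in balls. This identifies them up to isotopy.

\begin{proof}[Proof of Theorem \ref{general}]
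Let $\phi$ be a stabilization of $f$ that is isotopic to the identity of $M=X\#n(S^2\times S^2)$. Let $(R_0,G)$ be the standard dual pair, so that $M_{R_0}=M_G=X$ and $\phi_{R_0}=f$. In this proof a subscript on $R$ indexes whole systems of spheres.

\step{Step 1: finger and Whitney moves.} We first make the motion of $R_0$ generic with respect to $G$. Fix a smooth tubular neighbourhood $G\times\R^2$ that $R_0$ meets in fibres. In it let $H=G\times[0,1]$, with boundary $G\cup G'$. By \cite{EK} we can write $\phi=\phi_m\cdots\phi_1$, where $\phi_j$ is the end of an isotopy supported away from $G^j$, and $G^j$ is alternately $G$ and $G'$. Put $R_j=\phi_j\cdots\phi_1R_0$.

We may assume that each $R_j$ is smooth near $H$ and transverse to $G\cup G'$. Indeed $R_{j-1}$ and $R_j$ agree near $G^j$, so one isotopy $\eta_j$, supported there and commuting with $\phi_j$, makes both of them meet a neighbourhood of $G^j$ in fibres. A surface transverse to $H$ meets a bicollar in the product of a tame $1$-manifold and an interval. So a further isotopy $\zeta_j$, supported away from $G\cup G'$, makes $\eta_j\eta_{j+1}R_j$ smooth near $H$. Put $\varepsilon_j=\zeta_j\eta_j\eta_{j+1}$, with $\eta_1=\eta_m=\varepsilon_0=\varepsilon_m=1$, and replace $\phi_j$ by $\varepsilon_j\phi_j\varepsilon_{j-1}^{-1}$. This is still the end of an isotopy supported away from $G^j$.

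Let $s$ be a smooth translation along $H$ that carries $G'$ to $G$. When $G^j=G'$, write $\phi_j=s^{-1}(s\phi_js^{-1})s$. The middle factor is supported away from $G$. During the outer two, the moving spheres are smooth near $G$, so we can apply smooth general position. The motion of $R_0$ now consists of finger moves into $G$, Whitney moves, and ambient isotopies that preserve $G$ and are smooth near it. By \eqref{local}, each finger or Whitney move identifies the surgered manifolds before and after it.

A finger move is supported near an arc, which can be carried back through earlier isotopies and kept off earlier Whitney discs. So, as in \cite[\S4]{Q3}, we may do all finger moves first and all Whitney moves last, without changing the induced map of $M_{R_0}$. We then have two systems $R$ and $R'$, each obtained from $R_0$ by finger moves, and an isotopy preserving $G$ whose end $k$ takes $R$ to $R'$. The lifted isotopy preserves algebraic intersection numbers with the lifts of $G$. Hence it matches corresponding lifted components, and it preserves labels. The two sets of fingers therefore have the same labels, and after an isotopy preserving $R_0\cup G$ we have $R'=R$. By uniqueness of normal bundles we can make $k$ smooth near $R$ as well.

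Put $D=R\cup G$, and identify $M_R$ with $M_{R_0}=X$ by the finger moves. We have found
$$k\in\cG(D)\quad\text{with}\quad k_R=f,\quad k_G=1 .$$
Let $\cK\subset\cG(D)$ be the normal subgroup of those $h$ for which both $h_R$ and $h_G$ lie in $\cB(X)$.

\step{Step 2: fixing a neighbourhood of $D$.} Write $G^*$ for any parallel copy of a component of $G$ that misses the fingers. It meets $R$ once, misses $G$, and is unknotted in $M_G$.

Let $e$ be a curve in a component of $G$. The pushed-off disc is embedded, and its interior meets only $R$. Remove these intersections by tubing along disjoint arcs in $R$ into distinct spheres $G^*$. This gives a cap, and $(t_e)_R=1$ by \eqref{local}. The support of $t_e$ lies in a neighbourhood of the component of $G$, the arcs and the spheres $G^*$, and $t_e$ is smooth there. In $M_G$ this neighbourhood becomes $S^1\times D^3\natural(\natural\, S^2\times D^2)$, with null-homotopic core and unknotted cuffs. So $(t_e)_G\in\cB(X)$ by Lemma \ref{erase}, and $t_e\in\cK$. Curves in $R$ are treated symmetrically, by viewing the finger moves as moves of $G$.

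Local elements lie in $\cK$ by \eqref{local}. So $\cN\subset\cK$, and Lemma \ref{braids} gives $k^2\equiv k_1$ modulo $\cK$, where $k_1$ is the identity near $D$.

\step{Step 3: fixing the homotopy classes of the Whitney discs.} Let $E$ be the exterior of a thin neighbourhood of $D$, and let $F=\bigsqcup F_i\subset E$ be the Whitney discs that undo the finger moves. Take the Clifford torus at one corner of $F_i$. Compress it along a meridian of $R$, using a tube along $R$ and a sphere $G^*$. With disjoint tubes that avoid $\partial F$, we obtain disjoint embedded spheres $S_i\subset E$, with trivial normal bundles, such that $F_i$ meets $S_j$ in $\delta_{ij}$ points. They have two descriptions.
\begin{itemize}
\item[(a)] The Clifford torus bounds a solid torus that misses $R$ and has the meridian of $R$ as a longitude. Adding the thickened compressing disc gives a $3$-ball. So $S_i$ is unknotted in $M_R$.
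\item[(b)] $S_i$ is the sum of two spheres $G^*$, tubed along an arc in $R\sm G$.
\end{itemize}

Let $Y$ be the exterior of a regular neighbourhood of $D\cup F$ that is large enough to contain the $S_i$ and the spheres $G^*$. Join $Y$ to neighbourhoods of the $S_i$ by arcs missing $F$, to form $V=Y\natural(\natural_i\,S_i\times D^2)\subset E$. Every push $\beta$ of $V$ lies in $\cK$. Indeed $\beta_R\in\cB(X)$ by (a). By (b), in $M_G$ we can enlarge $V$ so that each of its arcs is replaced by two parallel arcs, whose cuffs are spheres $G^*$. Then $\beta_G$ is a push of the doubled arcs, so it too lies in $\cB(X)$.

The module $\pi_2E$ is generated by $\pi_2Y$ and the $S_j$. So $k_1F_i-F_i$ is congruent modulo the $S_j$ to some $\sigma_i\in\pi_2Y$. The two discs have the same framed boundary, so $w_2(\sigma_i)=0$. Hence there is a loop of framed arcs in $Y$ in which the $i$th arc sweeps out $\pm\sigma_i$, and by general position the arcs stay embedded and disjoint. The disc $F_i\cap V$ spans the $i$th arc, so the resulting push changes $F_i$ by $\sigma_i$ modulo the $S_j$. Pushes fix the classes $S_j$. Composing $k_1$ with the inverse of this push, we may assume that
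$$k_1F_i=F_i+\textstyle\sum_jy_{ij}S_j,\qquad y_{ij}\in\Z[\pi].$$
The discs $k_1F_i$ are disjoint, embedded and correctly framed, so $y_{ij}+\bar y_{ji}=0$ for all $i,j$. Such a matrix has the form $z-\bar z^{\,T}$. By \eqref{variation} it is realized by a product of barbell maps with cuffs parallel to the $S_i$, and these are pushes of $V$. We conclude that $k^2\equiv k_2$ modulo $\cK$, where $k_2$ is supported in $E$ and each $k_2F_i$ is homotopic to $F_i$ rel boundary.

\step{Step 4: fixing the Whitney discs.} Proposition \ref{isotopy} applies to $k_2$, and the product $\beta$ that it provides lies in $\cK$. So $k^8\equiv k_3$ modulo $\cK$, where $k_3$ is isotopic to $\beta^{-1}k_2^4$ in $E$ and preserves $F$. After a further isotopy $k_3$ is supported in $Y$. The identification of $M_R$ with $M_G$ is the identity on $Y$, so $(k_3)_R=(k_3)_G$. Therefore, modulo $\cB(X)$,
$$f^8=(k^8)_R\equiv(k_3)_R=(k_3)_G\equiv(k^8)_G=1 .$$
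The last sentence of the theorem follows from Proposition \ref{unlinked}.
\end{proof}

\section{Automorphisms of $S^1\times D^3$, $S^1\times S^3$ and the $4$-torus}\label{apps}

To apply Theorem \ref{general} we need to recognize stably trivial homeomorphisms. We use four known results.

\begin{enumerate}
\item \emph{The controlled $h$-cobordism theorem} \cite{Q1}, \cite[\S7.2]{FQ}. For a compact manifold $X$ and $\epsilon>0$ there is a $\delta>0$ with the following property. Every smooth $5$-dimensional $(\delta,h)$-cobordism that is $(\delta,1)$-connected over $X$, and a $\delta$-product along its sides, has a topological $\epsilon$-product structure. We also use the way this structure is constructed there. One finds a smooth handle decomposition with only $2$- and $3$-handles, isotopes the attaching spheres in the middle level, by finger moves and topological Whitney moves, until they form a dual pair with the belt spheres, and cancels the handles.
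\item \emph{The stable Whitney trick} \cite{Q2}. In such a middle level, the attaching spheres can be smoothly isotoped into dual position after connected sum with copies of $S^2\times S^2$.
\item \emph{Smooth stable isotopy} \cite[Theorem 2.5]{Ga3}. If $\Wh_2(\pi)=0$, a diffeomorphism of a compact oriented $4$-manifold that is smoothly pseudo-isotopic to the identity is smoothly stably isotopic to the identity.
\item \emph{The light bulb theorem} \cite[Theorems 1.2 and 10.1]{Ga1}. Let $(R,G)$ and $(R',G)$ be smooth dual pairs in an orientable $4$-manifold whose fundamental group has no $2$-torsion. If $R$ and $R'$ are componentwise homotopic and agree near $G$, then they are ambient isotopic by an isotopy that fixes a neighbourhood of $G$. By smoothing away from finitely many points, this also holds for locally flat spheres.
\end{enumerate}

\begin{prop}\label{stable}
Let $X$ be a smooth $4$-manifold such that $\pi$ has no $2$-torsion and $\Wh_2(\pi)=0$. Every homeomorphism $f$ of $X$ that is topologically pseudo-isotopic to the identity is stably trivial.
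\end{prop}

\begin{proof}
Let $\Psi$ be a pseudo-isotopy from the identity to $f$. Give $X\times I$ its product smoothing and the control map $\mathrm{pr}_X\circ\Psi^{-1}$. This map is the projection of a topological product, so (1) applies for every $\epsilon$. We obtain a middle level $M$, with belt spheres $G$ and attaching spheres $R$, where $M_G=X\times0$ and $M_R=X\times1$. We also obtain $\phi$, isotopic to the identity, such that $(\phi R,G)$ is a dual pair. The product structure induces the homeomorphism
$$\psi(\phi)\colon\ M_G\cong M_{\phi R}\longrightarrow M_R .$$
For small $\epsilon$ it is close to $f$, and so isotopic to $f$ by local contractibility \cite{EK}.

Sum with copies of $(S^2\times S^2)\times I$ along arcs that run through the cobordism and miss the handles and the support of the isotopy. The cobordism remains a smooth product, and $\psi(\phi)$ becomes a stabilization $f'$ of $f$. By (2) there is a smooth isotopy, with end $\phi'$, such that $(\phi'R,G)$ is a dual pair. Smooth cancellation shows that $\psi(\phi')$ is represented by a diffeomorphism that is smoothly pseudo-isotopic to the identity. It is stably trivial by (3).

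It remains to show that $\psi(\phi')^{-1}f'$ is stably trivial. Put $R_0=\phi R$ and $\chi=\phi'\phi^{-1}$. The class in question is the composite $M_G\cong M_{R_0}\to M_{\chi R_0}\cong M_G$ induced by $\chi$. It is unchanged if we compose $\chi$ with an isotopy that preserves $G$. So by (4) we may assume that $\chi R_0=R_0$, and then that $\chi$ is the identity near $R_0$. The class is now $\chi_{R_0}$. Apply (4) again, to $\chi G$ and $G$ with their common duals $R_0$. This makes $\chi$ the identity near $R_0\cup G$ without changing $\chi_{R_0}$. Then $\chi$ is a stabilization of $\chi_{R_0}$, and it is isotopic to the identity.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{closed}]
By asphericity, every homeomorphism of $S^1\times D^3$ is homotopic to the identity rel boundary. The triangles in $\Z$ are represented uniquely by $\{0,g,h\}$ with $0<2g<h$. So in all three cases we must show that $\pi_0\Homeo_0(X)$ is the product of $\Theta(X)$, free on the $\theta_\tau$, and a group of exponent dividing $16$.

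Let $X$ be $S^1\times D^3$ or $T^4$, and let $f\in\Homeo_0(X)$. The $5$-manifold $X\times I$ is topologically rigid rel boundary \cite[Essay V]{KS}, so a homotopy from the identity to $f$ can be replaced by a pseudo-isotopy. Free abelian groups are good and have $\Wh_2=0$. Proposition \ref{stable}, Theorem \ref{general} and Proposition \ref{relations} now give
\begin{equation}\label{sixteen}
f^{16}\in\Theta(X).
\end{equation}
Next let $f\in\Homeo_0(S^1\times S^3)$. We can isotope $f$ to fix a circle $S^1\times\{p\}$. It then fixes a neighbourhood of the circle, possibly after composing with the twist by the nontrivial loop in $SO(4)$. That twist is not homotopic to the identity, so it does not occur. Hence $f$ comes from $S^1\times D^3$, and \eqref{sixteen} holds in this case too.

For the closed manifolds, \eqref{sixteen}, Proposition \ref{value} and Lemma \ref{hom} show that every $\Phi_\ba$ is defined on all of $\pi_0\Homeo_0(X)$. For $S^1\times D^3$ we define $\Phi_\ba$ by extending homeomorphisms to $S^1\times S^3$. In each case the $\theta_\tau$ are a basis of $\Theta(X)$, by Corollary \ref{dual}. Write $f^{16}=\sum_\tau n_\tau(f)\theta_\tau$. Given $\tau$ and finitely many classes $f$, the same corollary provides a single $\ba$ and a single sign such that $n_\tau(f)=\pm16\,\Phi_\ba(f)$ for all of them. So $n_\tau/16$ is an integer-valued homomorphism, and
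$$f\longmapsto\textstyle\sum_\tau\frac{1}{16}\,n_\tau(f)\,\theta_\tau$$
is a retraction onto the central subgroup $\Theta(X)$. Its kernel is $\{f:f^{16}=1\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{balls}]
Cutting $S^1\times D^3$ along such a ball gives a compact submanifold of $\R\times D^3\subset\R^4$ bounded by a locally flat $3$-sphere. It is a $4$-ball by the topological Schoenflies theorem. So $\Homeo(S^1\times D^3)$ acts transitively on these $3$-balls. A homeomorphism preserving $\{1\}\times D^3$ is isotopic to the identity, by the Alexander trick in dimensions $3$ and $4$. Thus ambient isotopy classes of balls correspond bijectively to mapping classes, and Theorem \ref{main} applies.
\end{proof}

\end{document}
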